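\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{question}[subsection]{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\SL{\operatorname{SL}}
\newcommand\SO{\operatorname{SO}}
\newcommand\SU{\operatorname{SU}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\SV{\operatorname{SV}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Jac{\operatorname{Jac}}
\newcommand\var{\operatorname{var}}
\newcommand\dist{\operatorname{dist}}
\newcommand\op{\mathrm{op}}
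\newcommand\g{\mathfrak{g}}
\newcommand\cN{\mathcal{N}}
\newcommand\cW{\mathcal{W}}
\newcommand\cD{\mathcal{D}}

\begin{document}

\title[Stable vanishing of Lyapunov exponents]{Stable vanishing of Lyapunov exponents for random matrix products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the semisimple Lie groups in which Furstenberg's positivity theorem holds, for almost every choice of the matrices, along every non-periodic ergodic process: they are those with a factor of Hermitian type. In all other groups, for instance $\SL(d,\R)$ with $d\geq 3$, a single process of almost maximal entropy keeps the products bounded on an open set of tuples, and Avila's theorem on the density of positive Lyapunov exponents fails.
\end{abstract}

\maketitle

\section{Introduction}

Let $g_1,\dots,g_q$ be invertible real matrices and let $(x_n)$ be a stationary ergodic process with values in $\{1,\dots,q\}$. The first question about the random product $g_{x_0}\cdots g_{x_{n-1}}$ is whether it grows exponentially. For independent letters it does, barring algebraic obstructions. In this article we ask what remains of this fact when the matrices are generic and the process is arbitrary. The answer turns out to depend on the group in which the matrices lie.

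Throughout, $G$ is a non-compact connected semisimple linear Lie group, $K$ is a maximal compact subgroup, and $\kappa:G\to\mathfrak a^+$ is the Cartan projection. For $G=\SL(d,\R)$, the vector $\kappa(g)$ lists the logarithms of the singular values of $g$. Fix $q\geq 2$. By a \emph{process} we mean a probability measure $\nu$ on $\{1,\dots,q\}^{\Z}$ which is invariant and ergodic under the shift $T$. It is \emph{non-periodic} if its support is infinite. For a tuple $g\in G^q$ we put $Y_n(g,x)=g_{x_0}\cdots g_{x_{n-1}}$. By the theorem of Furstenberg--Kesten \cite{FK}, $\frac1n\kappa(Y_n(g,x))$ converges for $\nu$-almost every $x$ to a constant $\vec\lambda(\nu,g)\in\mathfrak a^+$, the Lyapunov vector.

Suppose that the letters are independent and uniformly distributed, and that $g$ generates a Zariski dense semigroup, as almost every tuple does. Then $\vec\lambda(\nu,g)\neq0$ by Furstenberg's theorem \cite{Furstenberg}, and $\vec\lambda(\nu,g)$ lies in the open Weyl chamber by Guivarc'h--Raugi \cite{GR} and Goldsheid--Margulis \cite{GM}. The following result refines both statements.

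\begin{theorem}[Sert \cite{Sert}, Breuillard--Sert \cite{BS}]\label{thm.sert}
Under these hypotheses, $\frac1n\kappa(Y_n)$ satisfies a large deviation principle (LDP) with a convex, lower semicontinuous rate function $I_g$. The set $\{I_g<\infty\}$ is the joint spectrum of $S=\{g_1,\dots,g_q\}$, that is, the Hausdorff limit of $\frac1n\kappa(S^n)$, and the Lyapunov vector is an interior point of it.
\end{theorem}

If the process may be chosen after the matrices, every interior point of the joint spectrum is a Lyapunov vector \cite{BS}. We are interested in the opposite order: the process is given, and the matrices are generic. Two theories address this situation. The first requires a remnant of independence, such as a local product structure, and then works in every group; see Ledrappier \cite{Ledrappier}, Bonatti--Viana \cite{BV}, Viana \cite{Viana} and \cite{BBCMVX}. The second, which originates in Kotani's work on Schr\"odinger operators \cite{Kotani,KS}, requires only non-periodicity. It led to Avila's theorem \cite{Avila} that, over any non-periodic dynamical system and in all the usual regularity classes, the $\SL(2,\R)$-cocycles with a positive Lyapunov exponent are dense. Xu \cite{Xu} extended this to symplectic and pseudo-unitary groups. To our knowledge it has remained open whether such statements hold in $\SL(d,\R)$ for $d\geq3$. Our first result decides the matter for every $G$.

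\begin{theorem}\label{thm.dichotomy}
1. If the centre of $K$ is infinite, then for every non-periodic process $\nu$ we have $\vec\lambda(\nu,g)\neq0$ for Haar almost every $g\in G^q$.\\[3pt]
2. If the centre of $K$ is finite, then for every $h<\log q$ there exist a process $\nu$ of entropy greater than $h$ and a non-empty open set $U\subset G^q$ such that
\begin{equation}\label{eq.bounded}
\sup\{\|Y_n(g,x)\| \,:\, g\in U,\ x\in\operatorname{supp}\nu,\ n\geq1\}<\infty .
\end{equation}
In particular, $\vec\lambda(\nu,g)=0$ for all $g\in U$.
\end{theorem}

\begin{remark}
1. The centre of $K$ is infinite exactly when $G$ has a simple factor of Hermitian type, that is, locally isomorphic to $\SU(m,n)$, $\Sp(2d,\R)$, $\SO(2,n)$, $\SO^*(2n)$, $E_{6(-14)}$ or $E_{7(-25)}$. The second case includes $\SL(d,\R)$ for $d\geq3$, all complex groups, and $\SO(n,1)^\circ$ for $n\geq3$.\\[3pt]
2. Almost every tuple in $U$ is Zariski dense. For these tuples the Lyapunov vector of $\nu$ is an extreme point of the joint spectrum, in contrast with Theorem \ref{thm.sert}.\\[3pt]
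3. For $\SL(2,\R)$ the first assertion is a form of Kotani's theorem on potentials taking finitely many values \cite{Kotani}. The main novelty is the second assertion.
\end{remark}

The same phenomenon occurs near every tuple that generates a dense semigroup, for example a symmetric generating set of $\SL(3,\Z[\frac12])$. The rate function of Theorem \ref{thm.sert} gives the exact amount of entropy that is available there. Vanishing on a whole neighbourhood of the tuple costs no more entropy than vanishing at the tuple itself.

\begin{theorem}\label{thm.entropy}
Suppose that the centre of $K$ is finite and that $p\in G^q$ generates a dense subsemigroup of $G$. Put $h_p=\log q-I_p(0)$. Then $h_p>0$, and:\\[3pt]
1. for every $h<h_p$, there exist a process $\nu$ of entropy greater than $h$ and a neighbourhood $U$ of $p$ satisfying \eqref{eq.bounded};\\[3pt]
2. every process with $\vec\lambda(\nu,p)=0$ has entropy at most $h_p$.
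\end{theorem}

In the second part of the article we allow perturbations that depend on the whole sequence $x$. Let $X$ be a subshift. For a continuous matrix-valued function $A$ on $X$, put
$$
\var_nA=\sup\{\|A(x)-A(y)\| : x_i=y_i \text{ for } |i|\leq n\},\qquad
\|A\|_{\SV}=\sup\|A\|+\sum_{n\geq0}\var_nA .
$$
Let $\SV(X,G)$ be the space of maps $A:X\to G$ with $\|A\|_{\SV}<\infty$, with the distance given by this norm. Each space of H\"older cocycles embeds continuously in it. We write $Y_n(A,x)=A(x)A(Tx)\cdots A(T^{n-1}x)$, and we regard a tuple $g$ as the cocycle $x\mapsto g_{x_0}$. (Passing to $A^{-1}$ converts this to the convention of multiplying on the left.)

\begin{theorem}\label{thm.rigid}
1. If the centre of $K$ is infinite, then for every subshift $X$ and every non-periodic process on $X$, the cocycles with non-zero Lyapunov vector are dense in $\SV(X,G)$.\\[3pt]
2. If the centre of $K$ is finite, there exist an infinite, minimal and uniquely ergodic subshift $X\subset\{1,2\}^{\Z}$ and a pair $\pi\in K^2$ with the following property. For every $A$ in a neighbourhood of $\pi$ in $\SV(X,G)$, there is a continuous map $h:X\to G$ such that
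$$A(x)=h(x)\,\pi_{x_0}\,h(Tx)^{-1}\qquad\text{for all } x\in X.$$
\end{theorem}

Thus an action of $\Z$ can carry a locally rigid cocycle. We record two consequences.

\begin{corollary}\label{cor.smooth}
Suppose that the centre of $K$ is finite. Let $f$ be a diffeomorphism of a compact manifold $M$ with a transverse homoclinic point, such as a hyperbolic automorphism of a torus. There exist a non-atomic ergodic invariant measure, supported on a hyperbolic set, and a smooth map $A_0:M\to K$ such that, for every $\alpha\in(0,1]$, all cocycles $A:M\to G$ which are $C^\alpha$-close to $A_0$ have zero Lyapunov vector.
\end{corollary}

So for $\SL(d,\R)$ with $d\geq3$, and for $\SL(2,\C)$, the analogue of Avila's theorem is false in all H\"older and smooth classes, and the hypothesis of local product structure cannot be removed from Viana's theorem \cite{Viana}. The second corollary shows that, in the symplectic case, positivity cannot be improved to simplicity of the spectrum.

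\begin{corollary}\label{cor.symplectic}
For $d\geq3$, there exist a non-periodic process and a non-empty open subset of $\Sp(2d,\R)^2$ on which the $d$ largest Lyapunov exponents are equal.
\end{corollary}

Let us compare these statements with earlier results on vanishing exponents. Bochi--Viana \cite{BochiViana} show that vanishing can be generic in the $C^0$ topology, without being open. Bochi--Bonatti--D\'iaz \cite{BBD} and Fakhari--Nassiri--Rajabzadeh \cite{FNR} obtain zero exponents and bounded products on open sets of systems by covering arguments, but their measure or orbit is chosen after the perturbation. Here it is fixed beforehand. A one-parameter precursor of our examples is the sequence of signs of Chandler-Wilde, Chonchaiya and Lindner, for which a non-self-adjoint hopping matrix has the whole unit disc in its spectrum; see \cite{CH} and the references there. Our construction was also suggested by the renormalization of matrix products by trace maps (see \cite{BGJ}), and by Thom's words which are almost constant on a compact group \cite{Thom}.

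\subsection{Overview of the argument}
A substitution on two letters acts on pairs of matrices. We look for one whose action, modulo conjugation, is \emph{contracting} near a pair $\pi\in K^2$. Iterating it then erases any small perturbation of $\pi$, including those that leave $K$.

The value of a word at $\pi$, together with its derivative, forms an element of a group of Euclidean motions with linear part in $K$. When the centre of $K$ is finite, $K$ fixes no non-zero vector in the Lie algebra of $G$, so these motions have no drift. We show that the positive words are then dense in a group which contains a copy of $K$. This provides substitutions with almost zero derivative, and a closing argument makes one of them recurrent. Theorem \ref{thm.rigid}.2 follows by renormalization.

To gain entropy, we replace each letter at each level by a large set of words with nearly the same value on a complex neighbourhood of the tuple. A pigeonhole argument keeps these values together. Its cost is polynomial in the level, while the lengths grow exponentially. The LDP counts the words available at the first level.

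When the centre of $K$ is infinite, it contains a circle which rotates a bounded symmetric domain, and we run Kotani's theory along this circle.

\subsection{Organization of the article}
Section \ref{sec.prelim} fixes notation. The contracting substitution is constructed in Section \ref{sec.contract}. Theorems \ref{thm.dichotomy}.2 and \ref{thm.entropy} are proved in Section \ref{sec.entropy}, and Theorem \ref{thm.rigid}.2 in Section \ref{sec.rigid}. Section \ref{sec.hermitian} treats the Hermitian case and can be read independently of Sections \ref{sec.contract}--\ref{sec.rigid}. In Section \ref{sec.examples} we deduce the corollaries and state some questions.

\section{Preliminaries from semisimple groups and substitutions}\label{sec.prelim}

\subsection{Semisimple groups}
We realize $G$ as a closed subgroup of $\SL(d,\R)$ which is stable under transposition, with $K=G\cap\SO(d)$. The group $K$ is connected. We denote by $\|.\|$ the Hilbert--Schmidt norm of a matrix or of a tuple of matrices, and by $\|.\|_{\op}$ the operator norm. The Cartan decomposition $\g=\mathfrak k\oplus\mathfrak p$ of the Lie algebra is orthogonal, and $\|\kappa(g)\|$ is the distance between the points $K$ and $gK$ of the symmetric space $G/K$. Let $G_\C\subset\SL(d,\C)$ be the connected subgroup with Lie algebra $\g+i\g$. It is closed.

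In the rest of this section and in Sections \ref{sec.contract}--\ref{sec.rigid}, \emph{the centre of $K$ is finite}. Then $K$ is semisimple, and
\begin{equation}\label{eq.nofixed}
\Ad(K)\text{ fixes no non-zero vector of }\g .
\end{equation}
This is clear for $\mathfrak k$. If $\xi\in\mathfrak p$ commutes with $\mathfrak k$, invariance of the Killing form shows that it also commutes with $\mathfrak p$, so $\xi=0$.

Let $\Omega\subset K^2$ be the set of pairs which generate a dense subgroup of $K$. Since $K$ is connected and semisimple, $\Omega$ is non-empty and open \cite{Field}. We shall often use that a compact subsemigroup of a topological group is a subgroup. In particular, a pair in $\Omega$ generates a dense subsemigroup of $K$.

\subsection{Words and substitutions}
Words never contain inverses. For a tuple $g$ and a word $w=a_1\cdots a_n$, we write $g(w)=g_{a_1}\cdots g_{a_n}$. A substitution $\tau$ on $\{1,2\}$ is a pair of non-empty words $\tau(1),\tau(2)$, extended to words and sequences by concatenation. It acts on pairs of matrices by
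$$\tau^*g=\big(g(\tau(1)),\,g(\tau(2))\big),$$
and $(\tau\circ\tau')^*=\tau'^*\circ\tau^*$. We call $\tau$ \emph{framed} if both of its words begin with $12$ and end with $12$. A composition of framed substitutions is framed.

\subsection{The derivative of a substitution}
Let $\pi\in K^2$ and $\xi\in\g^2$. For $g=(e^{\xi_1}\pi_1,e^{\xi_2}\pi_2)$ and $w=a_1\cdots a_n$, we have
\begin{equation}\label{eq.taylor}
g(w)=\big(1+\xi(w)+O_w(\|\xi\|^2)\big)\pi(w),\qquad
\xi(w):=\sum_{i=1}^n\Ad\big(\pi(a_1\cdots a_{i-1})\big)\xi_{a_i}.
\end{equation}
So the derivative of $\tau^*$ at $\pi$ is $D_\pi\tau(\xi)=(\xi(\tau(1)),\xi(\tau(2)))$. The directions tangent to the conjugacy class of $\pi$ form the image $B_\pi$ of the map
$$\partial_\pi:\g\to\g^2,\qquad \partial_\pi\eta=(\eta-\Ad(\pi_1)\eta,\ \eta-\Ad(\pi_2)\eta).$$
One has $D_\pi\tau\circ\partial_\pi=\partial_{\tau^*\pi}$. Let
$$\gamma(\tau,\pi)=\max_{\|\xi\|\leq1}\dist\big(D_\pi\tau(\xi),B_{\tau^*\pi}\big)$$
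be the norm of the induced map $\g^2/B_\pi\to\g^2/B_{\tau^*\pi}$. It is submultiplicative under composition and does not change when $\pi$ is conjugated in $K$. By \eqref{eq.nofixed}, $\partial_\pi$ is injective for $\pi\in\Omega$. Hence $\gamma(\tau,\cdot)$ is continuous on the set where $\tau^*\pi\in\Omega$.

\section{Existence of a contracting substitution}\label{sec.contract}

\subsection{Statement of the result}
All our examples come from the following proposition.

\begin{proposition}\label{prop.contract}
There exist a framed substitution $\sigma$, a non-empty compact set $\cN\subset\Omega$ with $\sigma^*\cN\subset\cN$, and constants $\delta,C>0$ with the following property. For each $\pi\in\cN$, there is a holomorphic map $c_\pi$ from $\{g\in G_\C^2:\|g-\pi\|<\delta\}$ to $G_\C$, which sends pairs in $G^2$ into $G$, such that $c=c_\pi(g)$ satisfies
\begin{equation}\label{eq.contract}
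\|c^{\pm1}-1\|\leq C\|g-\pi\|,\qquad
\|c^{-1}(\sigma^*g)c-\sigma^*\pi\|\leq\tfrac12\|g-\pi\| .
\end{equation}
\end{proposition}

\subsection{Semigroups of Euclidean motions}
The first lemma is the place where the finiteness of the centre does its work.

\begin{lemma}\label{lem.motions}
Let $V$ be a finite dimensional orthogonal representation of $K$ without non-zero fixed vectors. Let $P$ be a closed submonoid of $V\rtimes K$ whose image in $K$ is dense. Then $P$ is a group, and there exists $v_0\in V$ such that $(v_0-kv_0,k)\in P$ for all $k\in K$.
\end{lemma}

\begin{proof}
Let $H$ be the closed subgroup generated by $P$, and let $K'$ be the image in $K$ of its identity component $H^\circ$. The Lie algebra of $K'$ is normalized by a dense subgroup, so it is an ideal, and $K'$ is a closed normal subgroup of the semisimple group $K$. As a closed subgroup of $V\rtimes K$, the group $H$ is amenable, and so is the discrete group $H/H^\circ$. The image of the latter in $K/K'$ is dense, and it is virtually solvable by the Tits alternative \cite{Tits}. Therefore $K'=K$.

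By Levi's theorem, the Lie algebra of $H$ contains a subalgebra which projects isomorphically onto $\mathfrak k$. The corresponding subgroup is compact, so it fixes a point $v_0$ of the affine space $V$. It consists of the elements $(v_0-kv_0,k)$, $k\in K$. It remains to prove that $P=H$.

After conjugating by a translation, we may assume that $v_0=0$. Then $H=W\rtimes K$, where $W$ is a closed $K$-invariant subgroup of $V$. The discrete group $W\cap(W^\circ)^\perp$ is fixed pointwise by the connected group $K$, hence trivial. So $W$ is a linear subspace. We write elements of $H$ as $s=(v_s,k_s)$.

We claim that for each unit vector $e\in W$, some $s\in P$ satisfies $\langle v_s,e\rangle<0$. Suppose not, and let $W_1$ be the span of $Ke$. The vectors $e'\in W_1$ such that $\langle v_s,e'\rangle$ is bounded below for $s\in P$ form a convex cone. This cone contains $k_t^{-1}e$ for all $t\in P$, because
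$$0\leq\langle v_{ts},e\rangle=\langle v_t,e\rangle+\langle v_s,k_t^{-1}e\rangle .$$
So its closure contains $Ke$. Since $\int_Kke\,dk=0$, a linear form which is non-negative on $Ke$ vanishes on $W_1$. The cone is therefore dense in $W_1$ and, being convex, equal to $W_1$. It follows that the image of $P$ in the quotient $W_1\rtimes K$ of $H$ is bounded. Its closure is a compact semigroup, hence a group, and must then contain the image of $H$. This is impossible since $W_1\neq0$, and the claim is proved.

By compactness of the unit sphere, there exist a finite set $P_0\subset P$ and $a>0$ such that $\min_{s\in P_0}\langle v_s,e\rangle\leq-a$ for every unit vector $e\in W$. Hence there is $R>0$ such that, for each $(v,k)\in H$ with $|v|\geq R$, some $s\in P_0$ satisfies $|v+kv_s|^2\leq|v|^2-1$. Thus for every $t\in H$, the set $tP$ meets the compact set $H_R=\{s\in H:|v_s|\leq R\}$.

Now fix $s\in P$. Put $t_0=1$ and choose inductively $t_{n+1}\in t_nsP\cap H_R$. For $m>n$ we have $t_n^{-1}t_m\in sP$, and by compactness these elements come arbitrarily close to $1$. As $sP$ is closed, $s^{-1}\in P$. So $P$ is a closed subgroup, and $P=H$.
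\end{proof}

Applied to the first-order jets of words, this gives substitutions with small derivative.

\begin{lemma}\label{lem.jets}
Let $\pi\in\Omega$, $\pi'\in K^2$ and $\epsilon>0$. There is a framed substitution $\tau$ with $\|\tau^*\pi-\pi'\|<\epsilon$ and $\gamma(\tau,\pi)<\epsilon$.
\end{lemma}

\begin{proof}
Let $K$ act on $V=\operatorname{Hom}(\g^2,\g)$ through its adjoint action on $\g$. By \eqref{eq.nofixed}, it has no non-zero fixed vector. By \eqref{eq.taylor}, the map
$$j(w)=\big(\xi\mapsto\xi(w),\ \pi(w)\big)$$
is a morphism from the monoid of words to $V\rtimes K$. Lemma \ref{lem.motions} applies to the closure $P$ of its image. Since $P$ is a group, $j(12)Pj(12)=P$, so the words which begin and end with $12$ have dense image in $P$. For $a=1,2$, choose such a word $\tau(a)$ with $j(\tau(a))$ as close as we wish to $(v_0-\pi'_av_0,\pi'_a)$. Then $\tau^*\pi$ is close to $\pi'$, and $D_\pi\tau$ is close to the linear map $\partial_{\pi'}\circ v_0$, hence to $\partial_{\tau^*\pi}\circ v_0$. The last map takes its values in $B_{\tau^*\pi}$.
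\end{proof}

\subsection{Closing up}
We now pass from derivatives to neighbourhoods.

\begin{lemma}\label{lem.local}
Let $\tau$ be a substitution and let $\mathcal C\subset\Omega$ be a compact set such that $\tau^*\mathcal C\subset\Omega$ and $\gamma(\tau,\pi)\leq\frac13$ on $\mathcal C$. Then there exist $\delta,C>0$ and maps $c_\pi$, $\pi\in\mathcal C$, as in Proposition \ref{prop.contract}, with $\tau$ in place of $\sigma$. Moreover, $c_\pi$ sends pairs in $K^2$ into $K$.
\end{lemma}

\begin{proof}
Extend all linear maps to $\g+i\g$; this preserves their norms. For $g$ near $\pi$, write $g_a=e^{\xi_a}\pi_a$ with $\xi$ small, so that $\|g-\pi\|=\|\xi\|+O(\|\xi\|^2)$. Define $\eta$ by requiring that $\partial_{\tau^*\pi}\eta$ be the orthogonal projection of $D_\pi\tau(\xi)$ on $B_{\tau^*\pi}$, and put $c=c_\pi(g)=e^\eta$. The map $\xi\mapsto\eta$ is linear and is bounded uniformly in $\pi\in\mathcal C$. It sends $\g^2$ into $\g$. It also sends $\mathfrak k^2$ into $\mathfrak k$, since all the maps involved respect the orthogonal decomposition $\g=\mathfrak k\oplus\mathfrak p$. By \eqref{eq.taylor},
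$$\|c^{-1}(\tau^*g)c-\tau^*\pi\|=\|D_\pi\tau(\xi)-\partial_{\tau^*\pi}\eta\|+O(\|\xi\|^2)\leq\tfrac13\|\xi\|+O(\|\xi\|^2),$$
uniformly in $\pi$. It suffices to take $\delta$ small.
\end{proof}

The radius given by Lemma \ref{lem.local} depends on $\tau$, and it may be much smaller than the error $\epsilon$ of Lemma \ref{lem.jets}. For this reason a single application of Lemma \ref{lem.jets} is not enough, and we use recurrence.

\begin{proof}[Proof of Proposition \ref{prop.contract}]
Equip $K^2$ with the pseudo-distance $\min_{k\in K}\|k\pi k^{-1}-\pi'\|$, and denote its closed balls by $\mathcal B(\pi,r)$. Fix a ball $\cN_0\subset\Omega$ of positive radius. For a framed substitution $\tau$, the set
$$U_\tau=\{\pi\in\Omega:\ \tau^*\pi\in\operatorname{int}\cN_0,\ \gamma(\tau,\pi)<\tfrac13\}$$
is open and invariant under conjugation. By Lemma \ref{lem.jets}, these sets cover $\cN_0$. So $\cN_0$ is the union of finitely many compact sets $\mathcal C_\tau\subset U_\tau$. By Lemma \ref{lem.local}, there is $r>0$ such that, for each of these $\tau$ and each $\pi\in\mathcal C_\tau$,
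$$\mathcal B(\pi,r)\subset U_\tau\qquad\text{and}\qquad\tau^*\mathcal B(\pi,r)\subset\mathcal B(\tau^*\pi,r/2).$$
Start from any $\pi^0\in\cN_0$. Choose inductively $\tau_i$ with $\pi^i\in\mathcal C_{\tau_i}$, and put $\pi^{i+1}=\tau_i^*\pi^i\in\cN_0$. By compactness, there are $n<m$ with $\pi^m\in\mathcal B(\pi^n,r/2)$. Set $\sigma=\tau_n\circ\cdots\circ\tau_{m-1}$ and $\cN=\mathcal B(\pi^n,r)$.

For $\pi\in\cN$, the successive images of $\pi$ under $\tau_n^*,\tau_{n+1}^*,\dots$ stay in the balls $\mathcal B(\pi^i,r)\subset U_{\tau_i}$. Hence $\gamma(\sigma,\pi)\leq\frac13$, and $\sigma^*\pi\in\mathcal B(\pi^m,r/2)\subset\cN$. We conclude by applying Lemma \ref{lem.local} to $\sigma$ and $\cN$.
\end{proof}

From now on we fix $\sigma$, $\cN$, $\delta$ and a pair $\pi\in\cN$, and we put $\pi^j=(\sigma^*)^j\pi\in\cN$. In Sections \ref{sec.entropy} and \ref{sec.rigid}, implied constants depend only on these data and on $G$ and $q$. Let $\ell_j$ and $L_j$ be the smaller and the larger of the lengths of $\sigma^j(1)$ and $\sigma^j(2)$. Since $\sigma$ is framed, $\ell_{j+1}\geq\ell_j+L_j$. As $L_{j+1}\leq L_1L_j$, we get
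\begin{equation}\label{eq.lengths}
\ell_{j+1}\geq2\ell_j,\qquad L_{j+1}\leq L_1^2\,\ell_j\qquad(j\geq0).
\end{equation}

\section{Bounded products of large entropy}\label{sec.entropy}

\subsection{Replacing letters by sets of words}
The next proposition says that, once we have many words which approximate $\pi_1$ and $\pi_2$, the loss of a bounded amount of information per word is enough to keep the products bounded forever, on a whole neighbourhood.

\begin{proposition}\label{prop.pigeon}
There exist $\epsilon_0>0$ and $Q>0$ with the following property. Let $p\in G^q$, $n\geq1$ and $E>Q$. For $a=1,2$, let $\cW_0(a)$ be a set of at least $e^E$ words on $\{1,\dots,q\}$, of a common length $n_a\leq n$, such that $\|p(w)-\pi_a\|<\epsilon_0$ for all $w\in\cW_0(a)$. Then there exist a neighbourhood $U$ of $p$ and a process $\nu$ of entropy at least $(E-Q)/n$ which satisfy \eqref{eq.bounded}.
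\end{proposition}

\begin{proof}
Let $M=q\dim G$, and let $\Delta(r)\subset\C^M$ be the open polydisc of radius $r$. Using the exponential map, choose a holomorphic map $z\mapsto p^z$ from $\Delta(2)$ to $G_\C^q$ with bounded image, such that $p^0=p$ and the real points of $\Delta(1)$ parametrize a neighbourhood $U$ of $p$ in $G^q$. After rescaling, we have $\|p^z(w)-\pi_a\|<\epsilon_0$ for all $z\in\Delta(2)$ and $w\in\cW_0(a)$. Put $r_j=1+\frac1{j+1}$ and $\epsilon_j=2^{-j}\epsilon_0$.

\smallskip
\emph{Construction.} We define non-empty sets of words $\cW_j(1),\cW_j(2)$ and holomorphic maps $b_j:\Delta(r_j)\to G_\C$ and $g^j:\Delta(r_j)\to G_\C^2$ such that
\begin{equation}\label{eq.cluster}
\|b_j(z)^{-1}p^z(w)b_j(z)-g^j_a(z)\|\leq\epsilon_j\qquad(w\in\cW_j(a),\ z\in\Delta(r_j)),
\end{equation}
and such that $e_j=\sup_{\Delta(r_j)}\|g^j-\pi^j\|$ satisfies
\begin{equation}\label{eq.rec1}
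e_0=0,\qquad e_{j+1}\leq\tfrac12e_j+O(\epsilon_j).
\end{equation}
We start with $b_0=1$ and $g^0=\pi$. Suppose that the construction has reached level $j$. By \eqref{eq.rec1}, $\sum_{i\leq j}e_i=O(\epsilon_0)$. We fix $\epsilon_0$ so small that this forces $e_j<\delta$. Put $c_j(z)=c_{\pi^j}(g^j(z))$ and $b_{j+1}=b_jc_j$.

Let $a\in\{1,2\}$ and $\sigma(a)=a_1\cdots a_m$. For each word $w$ in the set of concatenations $\cW_j(a_1)\cdots\cW_j(a_m)$, it follows from \eqref{eq.cluster} that the holomorphic function
$$F_w(z)=b_{j+1}(z)^{-1}p^z(w)b_{j+1}(z)-c_j(z)^{-1}(\sigma^*g^j(z))_a\,c_j(z)$$
is $O(\epsilon_j)$ on $\Delta(r_j)$. By Cauchy's estimates, it is Lipschitz on $\Delta(r_{j+1})$ with constant $O((j+2)^2\epsilon_j)$. So there is a set of $O((j+2)^{4M})$ points of $\Delta(r_{j+1})$, independent of $w$, such that each value of $F_w$ on $\Delta(r_{j+1})$ is within $\epsilon_{j+1}/3$ of its value at the nearest point of the set. Cut the ball of possible values into $O(1)$ pieces of diameter $\epsilon_{j+1}/3$, and sort the words $w$ according to the pieces which $F_w$ visits at these points. There are at most $e^{Q_j}$ classes, where $Q_j=O((j+2)^{4M})$. Two functions in the same class differ by at most $\epsilon_{j+1}$ on $\Delta(r_{j+1})$.

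Let $\cW_{j+1}(a)$ be a largest class, and put $g_a^{j+1}(z)=b_{j+1}(z)^{-1}p^z(w_a)b_{j+1}(z)$ for one word $w_a$ in it. Then \eqref{eq.cluster} holds at level $j+1$, and \eqref{eq.rec1} follows from \eqref{eq.contract} and the bound on $F_{w_a}$.

\smallskip
\emph{Entropy.} The words of $\cW_j(a)$ have a common length, which is at least $2^j$ and at most $n|\sigma^j(a)|$. In particular the concatenations above are all distinct. Put $Q=\sum_j2^{-j}Q_j<\infty$. Since $|\sigma^{j+1}(a)|\geq2^j$, induction gives
\begin{equation}\label{eq.count}
\log\#\cW_j(a)\geq|\sigma^j(a)|\Big(E-\sum_{i<j}2^{-i}Q_i\Big)\geq|\sigma^j(a)|\,(E-Q).
\end{equation}
Let $\mathcal L$ be the set of factors of the words of all the $\cW_j(a)$. Let $X$ be the subshift of sequences all of whose factors belong to $\mathcal L$. By compactness, for each $m$ there is $m'$ such that, in any word of $\mathcal L$, the factors of length $m$ at distance at least $m'$ from both ends occur in $X$. So the topological entropy of $X$ is at least the exponential growth rate of $\mathcal L$, which is at least $(E-Q)/n$ by \eqref{eq.count}. Let $\nu$ be an ergodic measure of maximal entropy on $X$.

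\smallskip
\emph{Boundedness.} A proper prefix of a word of $\cW_J(a)$ can be written as $u_{J-1}\cdots u_0u$, where $u_j$ is a concatenation of at most $L_1$ words of $\cW_j(1)\cup\cW_j(2)$, and $|u|\leq n$. For $z\in\Delta(1)$, \eqref{eq.cluster} gives $p^z(u_j)=b_jM_jb_j^{-1}$ with $\|M_j\|_{\op}\leq(1+e_j+\epsilon_j)^{L_1}$. The value of the prefix is therefore
$$b_{J-1}\,M_{J-1}\,c_{J-2}^{-1}\,M_{J-2}\cdots c_0^{-1}\,M_0\,p^z(u).$$
Here $b_{J-1}=c_0\cdots c_{J-2}$, $\|c_j^{\pm1}\|_{\op}\leq1+O(e_j)$ and $\sum_j(e_j+\epsilon_j)<\infty$. So the values of all prefixes are uniformly bounded. So are their inverses, since the determinants equal $1$. Hence $p^z(w)$ is bounded uniformly in $w\in\mathcal L$ and $z\in\Delta(1)$, which gives \eqref{eq.bounded}.
\end{proof}

\subsection{Counting the initial words}
To produce the sets $\cW_0(a)$, we correct words of small norm by short suffixes.

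\begin{lemma}\label{lem.correct}
Let $H$ be $G$ or $K$, let $p\in H^q$ generate a dense subsemigroup of $H$, and let $O$ be a non-empty open subset of $H$. There is $C>0$ such that every $g\in H$ admits a word $w$ with $g\,p(w)\in O$ and $|w|\leq C(1+\|\kappa(g)\|)$.
\end{lemma}

\begin{proof}
On the compact set $\{g\in H:\|\kappa(g)\|\leq1\}$, finitely many words suffice by density. This settles the case $H=K$. If $H=G$, choose finitely many words $u$ such that the points $p(u)K$ come within $\frac12$ of every point of the unit sphere around $K$ in $G/K$. If $\|\kappa(g)\|>1$, one of them is within $\frac12$ of the point where this sphere meets the geodesic from $K$ to $g^{-1}K$. Then $\|\kappa(g\,p(u))\|\leq\|\kappa(g)\|-\frac12$, and we iterate.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm.dichotomy}.2 and \ref{thm.entropy}]
Let $p$ be as in Lemma \ref{lem.correct}. Suppose that $h_0>0$ is such that, for each $t>0$ and all large $n$, at least $e^{n(h_0-t)}$ words $w$ of length $n$ satisfy $\|\kappa(p(w))\|<tn$. Apply Lemma \ref{lem.correct} to the $\epsilon_0$-neighbourhood of $\pi_a$. It extends each such word by a suffix of length at most $C(1+tn)$. Keeping the most frequent length of the suffix, we obtain sets $\cW_0(a)$ to which Proposition \ref{prop.pigeon} applies. The resulting process has entropy at least
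$$\frac{n(h_0-t)-\log(1+C+Ctn)-Q}{n+C(1+tn)} .$$
This exceeds any given $h<h_0$ if $t$ is small and $n$ is large.

For $p=(\pi_1,\pi_2,1,\dots,1)\in K^q$ we can take $h_0=\log q$. This proves Theorem \ref{thm.dichotomy}.2.

Now let $p$ generate a dense subsemigroup of $G$. We first check that $h_p>0$. Let $O=\{g:\|\kappa(g)\|<1\}$. By Lemma \ref{lem.correct}, there is $C'$ such that, for each $g\in O$ and each letter $a$, some word $w$ of length at most $C'$ begins with $a$ and satisfies $g\,p(w)\in O$. Iterating $m$ times, we get $q^m$ distinct words with values in $O$ and with lengths between $m$ and $C'm$. The upper bound of the LDP and the lower semicontinuity of $I_p$ give $h_p\geq(\log q)/C'$.

The lower bound of the LDP, applied to open balls around $0$, shows that we can take $h_0=h_p$. This proves Theorem \ref{thm.entropy}.1.

Finally, let $\nu$ be a process of entropy $h$ with $\vec\lambda(\nu,p)=0$. By the Shannon--McMillan--Breiman theorem, for each $t>0$ and all large $n$, at least $e^{n(h-t)}$ words of length $n$ satisfy $\|\kappa(p(w))\|\leq tn$. The upper bound of the LDP gives $h-t\leq\log q-\inf_{\|v\|\leq t}I_p(v)$. Letting $t\to0$, we obtain $h\leq h_p$.
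\end{proof}

\section{Local rigidity}\label{sec.rigid}

\subsection{The subshift and its towers}
Let $X\subset\{1,2\}^\Z$ be the set of sequences all of whose factors occur in some $\sigma^j(1)$. Since $\sigma$ is primitive, $X$ is minimal and uniquely ergodic \cite{Queffelec}. For $y\in X$, we denote by $\sigma^jy\in X$ the substituted sequence, in which the block $\sigma^j(y_0)$ starts at position $0$.

The set $X$ is infinite. Otherwise it would be a single periodic orbit. All points of $\sigma^jX$ begin with $\sigma^{j-1}(1)$, so for large $j$ the set $\sigma^jX$ would be a single point. Then $\sigma^j(1)$ and $\sigma^j(2)$ would be powers of the same word, and the two entries of $\pi^j\in\Omega$ would commute. This is absurd.

We may therefore apply Moss\'e's recognizability theorem \cite{Mosse} (see also \cite{BSTY}): for each $j$, every $x\in X$ can be written in a unique way as
\begin{equation}\label{eq.tower}
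x=T^i\sigma^jy,\qquad y\in X,\quad 0\leq i<|\sigma^j(y_0)| .
\end{equation}
By compactness, $(y,i)$ depends continuously on $x$. We say that $x$ is a \emph{top of level $j$} if $i=|\sigma^j(y_0)|-1$.

\begin{proof}[Proof of Theorem \ref{thm.rigid}.2]
Let $\epsilon=\|A-\pi\|_{\SV}$ be small. Put $v_0=\var_0A$ and $v_{j+1}=L_{j+1}\var_{\ell_j}A$. By \eqref{eq.lengths}, the intervals $(\ell_j/2,\ell_j]$ are disjoint. Since $\var_nA$ is non-increasing, it follows that
$$\sum_jv_j\leq v_0+2L_1^2\sum_n\var_nA=O(\epsilon).$$
Fix two points $y^1,y^2\in X$ with $y^a_0=a$. We shall choose elements $b_j\in G$, starting with $b_0=1$. Given $b_j$, we define
$$A_j(y)=b_j^{-1}\,Y_{|\sigma^j(y_0)|}(A,\sigma^jy)\,b_j,\qquad g^j=(A_j(y^1),A_j(y^2)),\qquad e_j=\|g^j-\pi^j\| ,$$
and, for $x$ as in \eqref{eq.tower},
$$h_j(x)=Y_i(A,\sigma^jy)^{-1}\,b_j\,Y_i(\pi,\sigma^jy),\qquad B_j(x)=h_j(x)^{-1}A(x)h_j(Tx).$$
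The maps $h_j$ are continuous, $h_0=1$, and $h_j=b_j$ on $\sigma^jX$. If $x$ is not a top of level $j$, then $B_j(x)=\pi_{x_0}$. If it is, then $B_j(x)=Y_i(\pi,\sigma^jy)^{-1}A_j(y)$, so that
\begin{equation}\label{eq.top}
\|B_j(x)-\pi_{x_0}\|=\|A_j(y)-\pi^j_{y_0}\| .
\end{equation}

We prove the following by induction on $j$, with implied constants independent of $j$:
\begin{enumerate}
\item[(a)] if $j\geq1$, then $e_j\leq\frac12e_{j-1}+O(v_{j-1})$ and $\sup\|h_{j-1}^{-1}h_j-1\|=O(e_{j-1}+v_{j-1})$;
\item[(b)] $\sup\|h_j^{\pm1}\|_{\op}\leq2$;
\item[(c)] $\|A_j(y)-g^j_{y_0}\|\leq256\,v_j$ for all $y\in X$.
\end{enumerate}
These are clear for $j=0$. Suppose that they hold up to $j$. As $e_0=O(\epsilon)$, (a) gives
\begin{equation}\label{eq.sum}
\sum_{i\leq j}(e_i+v_i)=O(\epsilon).
\end{equation}
In particular $e_j<\delta$, and we put $c_j=c_{\pi^j}(g^j)\in G$ and $b_{j+1}=b_jc_j$.

\smallskip
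\emph{Proof of} (a). We have $A_{j+1}(y)=c_j^{-1}Y_{|\sigma(y_0)|}(A_j,\sigma y)c_j$. The product has at most $L_1$ factors, so (c) gives $\|g^{j+1}-c_j^{-1}(\sigma^*g^j)c_j\|=O(v_j)$. With \eqref{eq.contract}, this proves the first estimate. For the second, take $x$ as in \eqref{eq.tower} and write $y=T^{i'}\sigma y'$ with $0\leq i'<|\sigma(y'_0)|$. The definitions give
$$h_j(x)^{-1}h_{j+1}(x)=k^{-1}\,Y_{i'}(A_j,\sigma y')^{-1}\,c_j\,Y_{i'}(\pi^j,\sigma y')\,k,\qquad k=Y_i(\pi,\sigma^jy)\in K .$$
By (c) and \eqref{eq.contract}, this is $1+O(e_j+v_j)$.

\smallskip
\emph{Proof of} (b). By (a) and \eqref{eq.sum}, $\|h_{j+1}^{\pm1}\|_{\op}\leq e^{O(\epsilon)}\leq2$.

\smallskip
\emph{Proof of} (c). Let $y,y'\in X$ with $y_0=y_0'$, and put $m=|\sigma^{j+1}(y_0)|$. The points $T^i\sigma^{j+1}y$, $0\leq i<m$, include at most $L_1$ tops of level $j$. By \eqref{eq.top}, \eqref{eq.sum} and properties (b) and (c) at level $j$, any product of consecutive factors of $Y_m(A,\sigma^{j+1}y)$ has operator norm at most $4(1+O(\epsilon))^{L_1}\leq8$. The same holds for $y'$.

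Both words $\sigma^{j+1}(a)$ begin and end with $\sigma^j(12)$. So $\sigma^{j+1}y$ and $\sigma^{j+1}y'$ agree on $[-\ell_j,m+\ell_j)$, and corresponding factors of the two products differ by at most $\var_{\ell_j}A$. Replacing the factors one at a time, we get
$$\|Y_m(A,\sigma^{j+1}y)-Y_m(A,\sigma^{j+1}y')\|\leq64\,v_{j+1}.$$
Since $b_{j+1}$ is a value of $h_{j+1}$, conjugation by it multiplies this bound by at most $4$. This completes the induction.

\smallskip
By (a), (b) and \eqref{eq.sum}, the maps $h_j$ converge uniformly to a continuous map $h:X\to G$. By \eqref{eq.top} and (c), $B_j(x)\to\pi_{x_0}$. Hence $h(x)^{-1}A(x)h(Tx)=\pi_{x_0}$ for all $x\in X$.
\end{proof}

\section{Groups of Hermitian type}\label{sec.hermitian}

In this section the centre of $K$ is infinite. The argument follows Kotani \cite{Kotani}, with the family of rotations used in \cite{Avila,AK,Xu}. Its second step adapts the method of Breimesser--Pearson \cite{BP} and Remling \cite{Remling}.

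\subsection{Bounded symmetric domains}
The group $G$ acts transitively, through one of its simple factors, by holomorphic automorphisms on an irreducible bounded symmetric domain $\cD\subset\C^N$, $N\geq1$. We take $\cD$ in its Harish-Chandra realization and denote by $\Jac(g,z)$ the complex Jacobian determinant of $g$ at $z$. We need the following classical facts; see \cite[Ch.~II]{Satake} and \cite{FKo}.
\begin{enumerate}
\item[(H1)] $\cD$ is the open unit ball of a norm $|.|$. Each $g\in G$ extends biholomorphically to a neighbourhood of $\overline\cD$. There is a one-parameter subgroup $(r_\theta)$ of $K$ acting by $z\mapsto e^{i\theta}z$, and the eigenvalues of $\Ad(r_\theta)$ are $1$ and $e^{\pm i\theta}$.
\item[(H2)] In a suitable basis of $\g+i\g$, the function $\Jac(g,0)^{-1}$ is an $N\times N$ minor of $\Ad(g)$.
\item[(H3)] The formula $\phi(g0)=-\log|\Jac(g,0)|$ defines a continuous proper function $\phi:\cD\to[0,\infty)$. It is a positive multiple of $-\sum_i\log(1-s_i(z)^2)$, where the $s_i(z)$ are the singular values of $z$. In particular, $\phi(\zeta z)\leq|\zeta|\phi(z)$ for $|\zeta|\leq1$.
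\end{enumerate}
By the chain rule, $\phi(gz)-\phi(z)=-\log|\Jac(g,z)|$. The Carath\'eodory distance on $\cD$ is $G$-invariant and dominates the distance given by $|.|$. For each $r<1$, the multiplications by $\zeta$ with $|\zeta|\leq r$ are uniform strict contractions for this distance \cite{EH}.

\begin{proposition}\label{prop.kotani}
Let $\nu$ be a non-periodic process, and let $g\in G^q$ be such that the points $g_10,\dots,g_q0$ of $\cD$ are distinct. Write $gr_\theta=(g_1r_\theta,\dots,g_qr_\theta)$. Then the set
$$Z=\{\theta\in[0,2\pi):\vec\lambda(\nu,gr_\theta)=0\}$$
has Lebesgue measure zero.
\end{proposition}

For $|\zeta|\leq1$, consider the self-maps of $\cD$
$$F^+_n(\zeta,x)=g_{x_0}\circ\zeta\circ\cdots\circ g_{x_{n-1}}\circ\zeta,\qquad
F^-_n(\zeta,x)=\zeta\circ g_{x_{-1}}^{-1}\circ\cdots\circ\zeta\circ g_{x_{-n}}^{-1}.$$
Thus $F^+_n(e^{i\theta},x)$ is the action of $Y_n(gr_\theta,x)$, and $F_n^-(e^{-i\theta},T^nx)$ is its inverse. For $|\zeta|<1$, the contraction property shows that the limits
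$$m^\pm(\zeta,x)=\lim_{n\to\infty}F_n^\pm(\zeta,x)(z)\in\cD$$
exist and do not depend on $z\in\cD$. The convergence is uniform in $x$ and locally uniform in $\zeta$. So the functions $m^\pm$ are bounded, jointly continuous, and holomorphic in $\zeta$. The function $m^-$ depends only on the coordinates $x_n$ with $n<0$, and
\begin{equation}\label{eq.m}
m^+(\zeta,x)=g_{x_0}\big(\zeta\,m^+(\zeta,Tx)\big),\qquad m^+(0,x)=g_{x_0}0 .
\end{equation}
For each $x$ and almost every $\theta$, let $M^\pm(\theta,x)\in\overline\cD$ be the radial limit of $m^\pm(\cdot,x)$ at $e^{\pm i\theta}$. We refer to \cite{Garnett} for the standard facts on boundary values used below.

The first lemma says that, when the Lyapunov vector vanishes, the boundary value stays inside the domain.

\begin{lemma}\label{lem.inside}
For $\nu$-almost every $x$, we have $M^+(\theta,x)\in\cD$ for almost every $\theta\in Z$.
\end{lemma}

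\begin{proof}
The function
$$P_n(\zeta,x)=\prod_{j=0}^{n-1}\Jac\Big(g_{x_j},\ \zeta\,F^+_{n-1-j}(\zeta,T^{j+1}x)(0)\Big)^{-1}$$
is holomorphic in the unit disc and continuous on its closure. It satisfies $|\log|P_n||\leq Cn$ there, for a constant $C=C(g)$. By the chain rule,
$$P_n(e^{i\theta},x)=e^{iNn\theta}\Jac(Y_n(gr_\theta,x),0)^{-1}.$$
By (H1) and (H2), this is a trigonometric polynomial of degree at most $2Nn$. So $P_n(\cdot,x)$ is a polynomial of degree at most $2Nn$ without zeros in the closed disc. Summing over its zeros, we get $\operatorname{Re}(\zeta P_n'/P_n)\leq Nn$ in the disc.

The harmonic functions $u_n=\frac1n\int\log|P_n|\,d\nu$ converge locally uniformly to
$$u(\zeta)=-\int\log|\Jac(g_{x_0},\zeta m^+(\zeta,Tx))|\,d\nu(x).$$
By \eqref{eq.m}, the invariance of $\nu$ and (H3),
\begin{equation}\label{eq.u}
u(\zeta)=\int\big(\phi(m^+(\zeta,x))-\phi(\zeta m^+(\zeta,x))\big)\,d\nu(x)\geq(1-|\zeta|)\int\phi(m^+(\zeta,x))\,d\nu(x).
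\end{equation}
On the circle, $u_n(e^{i\theta})=\frac1n\int\phi(Y_n(gr_\theta,x)0)\,d\nu(x)$ lies in $[0,C]$, and by (H2) it tends to $0$ for $\theta\in Z$. So $u$ lies between $0$ and $C$ times the Poisson integral of the indicator function of the complement of $Z$. Hence $u(re^{i\theta})\to0$ as $r\to1$, for almost every $\theta\in Z$.

The harmonic function $r\,\partial u/\partial r$ is bounded above by $N$, so it has finite radial limits almost everywhere. Therefore, for almost every $\theta\in Z$, the ratio $u(re^{i\theta})/(1-r)$ stays bounded as $r\to1$. For such $\theta$, \eqref{eq.u} and Fatou's lemma show that $\liminf_{r\to1}\phi(m^+(re^{i\theta},x))<\infty$ for $\nu$-almost every $x$. Since $\phi$ is proper, the lemma follows from Fubini's theorem.
\end{proof}

The second lemma deduces that the past and the future give the same boundary values, at \emph{every} point of the support.

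\begin{lemma}\label{lem.reflection}
For every $y\in\operatorname{supp}\nu$, we have $M^+(\theta,y)=M^-(\theta,y)$ for almost every $\theta\in Z$.
\end{lemma}

\begin{proof}
By ergodicity, we can choose $x$ satisfying Lemma \ref{lem.inside} and a sequence $n\to\infty$ along which $T^nx\to y$. If uniformly bounded holomorphic functions converge locally uniformly in the disc, their boundary values converge in the weak-$*$ topology of $L^\infty$. So for each $z\in\cD$, as functions of $\theta$,
$$M^+(\theta,T^nx)\rightharpoonup M^+(\theta,y),\qquad
Y_n(gr_\theta,x)^{-1}z=F_n^-(e^{-i\theta},T^nx)(z)\rightharpoonup M^-(\theta,y).$$
By \eqref{eq.m}, we also have $M^+(\theta,T^nx)=Y_n(gr_\theta,x)^{-1}M^+(\theta,x)$ for almost every $\theta$.

Let $\epsilon>0$. Up to a null set, $Z$ is a countable union of measurable sets $E$, on each of which $M^+(\theta,x)$ is within Carath\'eodory distance $\epsilon$ of a single point $z_E\in\cD$. As $G$ acts by isometries,
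$$|M^+(\theta,T^nx)-Y_n(gr_\theta,x)^{-1}z_E|\leq\epsilon\qquad\text{for almost every }\theta\in E.$$
This bound passes to weak-$*$ limits. Hence $|M^+(\theta,y)-M^-(\theta,y)|\leq\epsilon$ almost everywhere on $Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.kotani}]
The support of $\nu$ contains two points $y,y'$ with $y_n=y'_n$ for all $n<0$ and $y_0\neq y'_0$. Indeed, otherwise a bounded number of consecutive letters would determine the next one, by compactness, and the support would be finite. We have $M^-(\cdot,y)=M^-(\cdot,y')$. By Lemma \ref{lem.reflection}, the bounded holomorphic functions $m^+(\cdot,y)$ and $m^+(\cdot,y')$ have the same boundary values almost everywhere on $Z$. If $Z$ had positive measure, they would be equal. At $\zeta=0$ this would give $g_{y_0}0=g_{y_0'}0$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm.dichotomy}.1 and \ref{thm.rigid}.1]
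Let $\mathcal Z\subset G^q$ be the Borel set on which $\vec\lambda(\nu,\cdot)$ vanishes. Almost every tuple $g$ satisfies the hypothesis of Proposition \ref{prop.kotani}, so $\int_0^{2\pi}1_{\mathcal Z}(gr_\theta)\,d\theta=0$ for almost every $g$. Integrating in $g$ and using the invariance of Haar measure, we find that $\mathcal Z$ is a null set.

Now let $A\in\SV(X,G)$. Define $A_m$ by choosing one value of $A$ on each cylinder of $X$ determined by the coordinates in $[-m,m]$. Then
$$\|A-A_m\|_{\SV}\leq(2m+1)\var_mA+\sum_{n\geq m}\var_nA .$$
This tends to $0$, because the variations are summable and non-increasing. The cocycle $A_m$ is a tuple indexed by the blocks of length $2m+1$, and the process of these blocks is ergodic and non-periodic. By the first part, arbitrarily small perturbations of this tuple have non-zero Lyapunov vector.
\end{proof}

\section{Further examples and questions}\label{sec.examples}

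\begin{proof}[Proof of Corollary \ref{cor.smooth}]
By the Birkhoff--Smale theorem (see \cite{KH}), $f$ has a horseshoe. That is, there exist $m\geq1$ and a H\"older homeomorphism $\iota$ from $\{1,2\}^\Z$ onto a hyperbolic set $\Lambda$ of $f^m$, such that $f^m\circ\iota=\iota\circ T$ and the sets $\Lambda,f\Lambda,\dots,f^{m-1}\Lambda$ are disjoint. Take $X$ and $\pi$ from Theorem \ref{thm.rigid}.2, and let $\nu$ be the invariant measure of $X$. The measure $\frac1m\sum_{i<m}f^i_*\iota_*\nu$ is non-atomic and ergodic.

Since $K$ is connected, there is a smooth map $A_0:M\to K$ which equals $\pi_a$ on $\iota(\{x_0=a\})$ and equals $1$ on $f^i\Lambda$ for $0<i<m$. The map
$$A\mapsto\big(A\cdot(A\circ f)\cdots(A\circ f^{m-1})\big)\circ\iota$$
is continuous from $C^\alpha(M,G)$ to $\SV(X,G)$, and it sends $A_0$ to $\pi$. By Theorem \ref{thm.rigid}.2, the products of any $A$ close to $A_0$ are bounded over the support of the measure.
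\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.symplectic}]
Take $X$ and $\pi\in\SO(d)^2$ from Theorem \ref{thm.rigid}.2 for $\SL(d,\R)$. For $a=1,2$, let $g_a=\left(\begin{smallmatrix}\alpha_a&\beta_a\\ \gamma_a&\delta_a\end{smallmatrix}\right)\in\Sp(2d,\R)$ be close to $\operatorname{diag}(2\pi_a,\frac12\pi_a)$. The maps $m\mapsto(\alpha_a+m\gamma_a)^{-1}(\beta_a+m\delta_a)$ are $\frac12$-contractions of the closed unit ball of $d\times d$ matrices. Composing them along the past of $x$, we obtain a function $m(x)$ with $\|m\|\leq1$ and $\var_nm\leq2^{1-n}$, such that
$$\big(1\ \ m(x)\big)\,g_{x_0}=B(x)\,\big(1\ \ m(Tx)\big),\qquad B(x)=\alpha_{x_0}+m(x)\gamma_{x_0}.$$
As the $\gamma_a$ are small, $(\det B)^{-1/d}B$ is close to $\pi$ in $\SV(X,\SL(d,\R))$. By Theorem \ref{thm.rigid}.2, all Lyapunov exponents of $B$ are equal to $\lambda=\frac1d\int\log\det B\,d\nu>0$. So $\lambda$ is an exponent of $g$ of multiplicity at least $d$. By symplectic symmetry, the other $d$ exponents equal $-\lambda$.
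\end{proof}

The process in Theorem \ref{thm.rigid}.2 has zero entropy, whereas the processes of large entropy in Theorem \ref{thm.dichotomy}.2 are only shown to withstand perturbations of the tuple. Moreover, the measure in Corollary \ref{cor.smooth} is singular. Our arguments leave the following open.

\begin{question}
Can the Lyapunov exponents vanish on an open set of H\"older $\SL(3,\R)$-cocycles over a process of positive entropy? Can they vanish on an open set of smooth $\SL(3,\R)$-cocycles over an ergodic volume-preserving diffeomorphism?
\end{question}

In the Hermitian case, there is room between Theorem \ref{thm.dichotomy}.1 and Corollary \ref{cor.symplectic}.

\begin{question}
Given a non-periodic process, are all Lyapunov exponents non-zero for almost every tuple in $\Sp(2d,\R)^q$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Avila} A. Avila, \emph{Density of positive Lyapunov exponents for $\SL(2,\R)$-cocycles}, J. Amer. Math. Soc. 24 (2011).

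\bibitem{AK} A. Avila, R. Krikorian, \emph{Monotonic cocycles}, Invent. Math. 202 (2015).

\bibitem{BGJ} M. Baake, U. Grimm, D. Joseph, \emph{Trace maps, invariants, and some of their applications}, arXiv:math-ph/9904025.

\bibitem{BSTY} V. Berth\'e, W. Steiner, J. Thuswaldner, R. Yassawi, \emph{Recognizability for sequences of morphisms}, Ergodic Theory Dynam. Systems 39 (2019).

\bibitem{BBCMVX} M. Bessa, J. Bochi, M. Cambrainha, C. Matheus, P. Varandas, D. Xu, \emph{Positivity of the top Lyapunov exponent for cocycles on semisimple Lie groups over hyperbolic bases}, Bull. Braz. Math. Soc. 49 (2018).

\bibitem{BBD} J. Bochi, C. Bonatti, L. J. D\'iaz, \emph{Robust vanishing of all Lyapunov exponents for iterated function systems}, Math. Z. 276 (2014).

\bibitem{BochiViana} J. Bochi, M. Viana, \emph{The Lyapunov exponents of generic volume-preserving and symplectic maps}, Ann. of Math. 161 (2005).

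\bibitem{BV} C. Bonatti, M. Viana, \emph{Lyapunov exponents with multiplicity 1 for deterministic products of matrices}, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem{BP} S. V. Breimesser, D. B. Pearson, \emph{Asymptotic value distribution for solutions of the Schr\"odinger equation}, Math. Phys. Anal. Geom. 3 (2000).

\bibitem{BS} E. Breuillard, C. Sert, \emph{The joint spectrum}, J. London Math. Soc. 103 (2021); arXiv:1809.02404.

\bibitem{CH} S. N. Chandler-Wilde, R. Hagger, \emph{On symmetries of the Feinberg--Zee random hopping matrix}, arXiv:1509.00791.

\bibitem{EH} C. J. Earle, R. S. Hamilton, \emph{A fixed point theorem for holomorphic mappings}, Proc. Sympos. Pure Math. 16, Amer. Math. Soc., 1970.

\bibitem{FNR} A. Fakhari, M. Nassiri, H. Rajabzadeh, \emph{Stable local dynamics: expansion, quasi-conformality and ergodicity}, preprint (2021).

\bibitem{FKo} J. Faraut, A. Kor\'anyi, \emph{Function spaces and reproducing kernels on bounded symmetric domains}, J. Funct. Anal. 88 (1990).

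\bibitem{Field} M. Field, \emph{Generating sets for compact semisimple Lie groups}, Proc. Amer. Math. Soc. 127 (1999).

\bibitem{Furstenberg} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963).

\bibitem{FK} H. Furstenberg, H. Kesten, \emph{Products of random matrices}, Ann. Math. Statist. 31 (1960).

\bibitem{Garnett} J. B. Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.

\bibitem{GM} I. Ya. Goldsheid, G. A. Margulis, \emph{Lyapunov exponents of a product of random matrices}, Russian Math. Surveys 44 (1989).

\bibitem{GR} Y. Guivarc'h, A. Raugi, \emph{Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence}, Z. Wahrsch. Verw. Gebiete 69 (1985).

\bibitem{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.

\bibitem{Kotani} S. Kotani, \emph{Jacobi matrices with random potentials taking finitely many values}, Rev. Math. Phys. 1 (1989).

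\bibitem{KS} S. Kotani, B. Simon, \emph{Stochastic Schr\"odinger operators and Jacobi matrices on the strip}, Comm. Math. Phys. 119 (1988).

\bibitem{Ledrappier} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lecture Notes in Math. 1186, Springer, 1986.

\bibitem{Mosse} B. Moss\'e, \emph{Reconnaissabilit\'e des substitutions et complexit\'e des suites automatiques}, Bull. Soc. Math. France 124 (1996).

\bibitem{Queffelec} M. Queff\'elec, \emph{Substitution dynamical systems: spectral analysis}, Lecture Notes in Math. 1294, Springer, 2nd ed., 2010.

\bibitem{Remling} C. Remling, \emph{The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. 174 (2011).

\bibitem{Satake} I. Satake, \emph{Algebraic structures of symmetric domains}, Iwanami Shoten and Princeton Univ. Press, 1980.

\bibitem{Sert} C. Sert, \emph{Large deviation principle for random matrix products}, Ann. Probab. 47 (2019); arXiv:1704.00615.

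\bibitem{Thom} A. Thom, \emph{Convergent sequences in discrete groups}, Canad. Math. Bull. 56 (2013).

\bibitem{Tits} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).

\bibitem{Viana} M. Viana, \emph{Almost all cocycles over any hyperbolic system have nonvanishing Lyapunov exponents}, Ann. of Math. 167 (2008).

\bibitem{Xu} D. Xu, \emph{Density of positive Lyapunov exponents for symplectic cocycles}, J. Eur. Math. Soc. 21 (2019).

\end{thebibliography}

\end{document}
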